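\documentclass{amsart}
\usepackage{amssymb, amsthm, enumerate, mathtools}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fM}{\mathfrak{M}}
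\newcommand{\fO}{\mathfrak{O}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\Ab}{\overline{\mathrm{Ab}}}
\newcommand{\et}{\text{\normalfont{\'et}}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Torsion zero-cycles on K3 surfaces]{Torsion zero-cycles on K3 surfaces over class fields of imaginary quadratic fields}
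\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We prove that a K3 surface over $\QQ$ of geometric Picard number 20 has only finitely many torsion zero-cycles, over $\QQ$ and over every ring class field and every odd-degree abelian extension of its CM field. We also show that the $p$-adic regulator on its $K_1$ has the image predicted by Bloch and Kato, for all $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The main result}

The Chow groups of a smooth projective variety over a number field are conjectured to be finitely generated, so their torsion subgroups should be finite. We prove this finiteness for a class of surfaces of positive geometric genus.

Let $X$ be a K3 surface or an abelian surface over $\QQ$. Write $T(X)$ for the transcendental part of $H^2_{\et}(X_{\Qb}, \Qp(1))$, and $t \ge 2$ for its dimension. If $t = 2$, the transcendental lattice is a definite binary quadratic form, and so determines an imaginary quadratic field $K$.

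\begin{theorem*}[Theorem \ref{thm:main}]
 Let $H$ be a number field, and assume that we are in one of the following two cases:
 \begin{enumerate}[(i)]
  \item $t = 2$, and $H$ lies in the compositum of a ring class field of $K$ and an abelian extension of $\QQ$ of odd degree;
  \item $t = 3$, the character $\det T(X)$ is trivial, and $H = \QQ$.
 \end{enumerate}
 Then the torsion subgroup of $\CH_0(X_H)$ is finite. Moreover, for every prime $p$, the image of the regulator
 \[ \CH^2(X_H, 1) \otimes \Qp \to H^1\left(H, H^2_{\et}(X_{\Qb}, \Qp(2))\right) \]
 is the Bloch--Kato subspace $H^1_g$.
\end{theorem*}

The second assertion is the surjectivity predicted by \cite[Conjecture 5.3]{BK}. No prime is excluded, and nothing is assumed about the reduction of $X$ or about any $L$-value.

Case (i) covers all K3 surfaces over $\QQ$ of geometric Picard number 20, for instance all diagonal quartics. The field $H$ can be $\QQ$, or any abelian extension of $K$ of odd degree, such as a layer of the $\Zp^2$-extension for odd $p$. Case (ii) covers a quadratic twist of any elliptic K3 surface with a section over $\QQ$ of geometric Picard number 19.

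\subsection{Relation to the work of Lei, Loeffler and Zerbes}

In \cite{LLZ}, classes in $K_1$ of products of modular curves are used to bound the Selmer group of $V(f)(\psi)(1)$. Here $f$ is a weight 2 newform without CM and $\psi$ is a Gr\"ossencharacter of $K$ of infinity-type $(-1,0)$. This representation occurs in $H^2$ of a surface, and the geometric purpose of such Selmer groups, going back to Bloch, is to control torsion cycles of codimension 2.

Case (i) of our theorem carries this out when $f$ has CM by $K$, over fields which include all the ray class $p$-extensions $K(\mathfrak{n})$ of \emph{op.cit.} Two things are needed beyond a Selmer bound at one prime. The first is a motivic class with prescribed boundary at every place, including those of additive reduction. We obtain these from Shimura curves over auxiliary totally real fields (\S\ref{sect:classes}). The second is a local condition on torsion classes which holds for all $p$, with an error independent of $p$ (\S\ref{sect:local}).

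We do \emph{not} prove finiteness of torsion for $f$ without CM twisted by $\psi$. The simplest such surface is a product of two non-isogenous elliptic curves. It acquires extra divisors at the primes where the two curves become isogenous, and our construction does not reach these.

\subsection{Relations to other work}

When $H^2(X, \cO_X) = 0$, finiteness of $\CH^2(X)_{\tors}$ is due to Colliot-Th\'el\`ene and Raskind \cite{CTR} and to Salberger. For positive geometric genus we follow the strategy of Langer and Saito \cite{LS}, which rests on the classes of Mildenhall \cite{Mil} and Flach \cite{Fla92}. It has been applied to squares of elliptic curves over $\QQ$ \cite{LS, La97, LR}, and to two K3 surfaces of Picard number 20: the elliptic modular surface of level 4 over $\QQ$ \cite{La98}, and the Fermat quartic over $\QQ$ and $\QQ(i)$ \cite{Ots}. These results concern the $p$-primary part for $p \ge 5$. The introduction of \cite{SS} lists the corresponding cases of the regulator conjecture.

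Our classes are those of Mildenhall and Flach, with the unit $\Delta(z)/\Delta(\ell z)$ replaced by the isomorphism of canonical bundles which underlies it. Zero-cycles built from the canonical class of a Shimura curve are studied on the generic fibre by Qiu \cite{Qiu}. The argument of \S\ref{sect:adjsel} is a form of Flach's; compare Weston \cite{Wes}. We give it because we need all $p$ at once, and we do not claim its conclusion as new: see \cite{Rub, DFG, NT, KhP}. Work of Skinner and Sweeting on adjoint Selmer groups in parallel weight 2 is announced in \cite{KhP}. We have not seen it, and it may overlap with \S\ref{sect:classes}.

\section{Torsion cycles and boundary maps}

Varieties are smooth and projective, but need not be geometrically connected. Motives are effective Chow motives with rational coefficients, and $\LL$ is the Lefschetz motive.

\subsection{Definitions}

For a variety $X$ over a number field $F$, put
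\[ \sK(X) = H^3_{\mot}(X, \ZZ(2)) = \CH^2(X,1), \qquad \sN(X) = H^3_{\mot}(X, \QQ/\ZZ(2)). \]
There is an exact sequence
\begin{equation}\label{eq:bloch}
 0 \to \sK(X) \otimes \QQ/\ZZ \to \sN(X) \to \CH^2(X)_{\tors} \to 0,
\end{equation}
and by the theorem of Merkurjev and Suslin \cite{MS} the map $\sN(X) \to H^3_{\et}(X, \QQ/\ZZ(2))$ is injective.

Let $\cX$ be a smooth projective model of $X$ over a Dedekind ring, with closed fibres $X_v$. For $\Lambda = \ZZ$, $\ZZ/m$ or $\QQ/\ZZ$ we have the localization sequence \cite{Gei}
\begin{multline}\label{eq:loc}
 H^3_{\mot}(\cX, \Lambda(2)) \to H^3_{\mot}(X, \Lambda(2)) \\ \xrightarrow{\ \partial\ } \bigoplus_v \Pic(X_v) \otimes \Lambda \to \CH^2(\cX) \otimes \Lambda.
\end{multline}
The map $\partial$ commutes with correspondences, which act on $X_v$ by specialization.

Let $\Ab$ be the quotient of the category of abelian groups by the groups of finite exponent. It is abelian and $\QQ$-linear, so all the functors above extend to functors from motives to $\Ab$. Concretely, their value on $(X,e)$ is the image of a positive integer multiple of $e$.

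\begin{definition}\label{def:good}
 A motive $M$ over $F$ is \emph{good} if:
 \begin{enumerate}[(a)]
  \item $\CH^2(M)_{\tors}$ is zero in $\Ab$;
  \item for some finite set of places $S$, the map $\sK(M) \otimes \QQ \to \bigoplus_{v \notin S} \Pic(M_v) \otimes \QQ$ is surjective;
  \item for every $p$, the image of $\sK(M) \otimes \Qp$ in $H^1(F, H^2_{\et}(\overline{M}, \Qp(2)))$ is $H^1_g$.
 \end{enumerate}
\end{definition}

Here $H^1_g$ consists of the classes which are unramified at almost all places and lie in the local $H^1_g$ above $p$. Direct sums and direct summands of good motives are good. A motive over $F$ is good if and only if it is good when regarded as a motive over $\QQ$.

The motive $\LL$ over $F$ is good. Indeed $\CH^2(\LL) = 0$ and $\sK(\LL) = F^\times$, so (b) and (c) follow from Kummer theory and the finiteness of the class number.

\subsection{A criterion for finiteness}

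For a surface $X$ we use Murre's decomposition $h(X) = \bigoplus_{i=0}^4 h^i(X)$; see \cite{KMP}.

\begin{proposition}\label{prop:criterion}
 If $X$ is a surface over a number field $F$ and $h^2(X)$ is good, then $\CH^2(X)_{\tors}$ is finite.
\end{proposition}

\begin{proof}
 There is a curve $C$ such that $h^0(X)$ and $h^1(X)$ are summands of $h(C)$, while $h^3(X)$ and $h^4(X)$ are summands of $h(C) \otimes \LL$. We have $\CH^2(C) = 0$, and $\Pic(C)_{\tors}$ is finite. With (a), this shows that $\CH^2(X)_{\tors}$ is killed by some $n \ge 1$.

 Choose $S$ as in (b), containing the primes above $n$ and such that $X$ has a smooth projective model $\cX$ over the $S$-integers. The group $\Pic(X_v) \otimes \QQ$ embeds in $H^2$, so the projector defining $h^2(X)$ acts on it as the identity. Hence $\sK(X) \otimes \QQ/\ZZ$ surjects onto $\bigoplus_{v \notin S} \Pic(X_v) \otimes \QQ/\ZZ$.

 By \eqref{eq:bloch} and \eqref{eq:loc}, the group $\CH^2(X)_{\tors}$ is therefore a quotient of the image of $H^3_{\mot}(\cX, \QQ/\ZZ(2))$ in $\sN(X)$. For $p \mid n$, the $p$-part of this image is a subquotient of $H^3_{\et}(\cX, \Qp/\Zp(2))$, by Merkurjev--Suslin. The latter group is cofinitely generated, and a cofinitely generated group of finite exponent is finite.
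\end{proof}

\section{Flach classes in motivic cohomology}\label{sect:classes}

\subsection{Setup}\label{sect:setup}

Let $f$ be a newform of weight 2, of any level and character. Let $L$ be its coefficient field, of degree $g$ and with ring of integers $\fO$. Let $A/\QQ$ be the associated abelian variety, chosen in its isogeny class so that $\fO$ acts. We write $\rho$ for the representation on $T_pA$, and $\rho_\lambda$ for its components at the primes $\lambda \mid p$ of $L$. Put
\[ R = \End_{\fO \otimes \Zp}(T_pA), \qquad R^0 = \ker(\Tr: R \to \fO \otimes \Zp), \qquad V = R^0[1/p]. \]

We call a number field \emph{allowable} if it is totally real of odd degree and its Galois closure is solvable. Let $F$ be allowable. In \S\S\ref{sect:classes}--\ref{sect:selmer}, $X$ denotes $A \times A^\vee$ over $F$, and $\cP$ its Poincar\'e bundle.

We have $h^1(A^\vee) = h^1(A)^\vee \otimes \LL$, so the summand $h^1(A) \otimes h^1(A^\vee)$ of $h(X)$ is an internal endomorphism algebra, twisted by $\LL$. Its $L$-linear trace zero part is a motive $\Ad(f)_F$, whose realization in $H^2_{\et}(\overline{X}, \Qp(1))$ is $V$.

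We fix an integral correspondence $\varepsilon$ on $X$ which is $n_\varepsilon \ge 1$ times the projector defining $\Ad(f)_F$ and satisfies $\varepsilon^2 = n_\varepsilon \varepsilon$. The cohomology of $\overline{X}$ is torsion-free. So $\varepsilon$ kills $H^i(\overline{X}, \Zp)$ for $i \ne 2$, and maps $H^2(\overline{X}, \Zp(1))$ into $R^0$.

Choose a finite Galois extension $F'/F$ over which $A$ is semistable, with split tori. Since $\fO$ acts on the character groups of these tori, each reduction is either good or totally toric. Let $\Sigma$ be the set of finite places of $F$ of potentially good reduction, and $\cS$ the open subscheme of $\Spec \cO_{F'}$ lying over $\Sigma$. Then $A$ extends to an abelian scheme $\cA/\cS$, and we put $\cX = \cA \times_{\cS} \cA^\vee$. \emph{The boundary of a class on $X$ will mean the boundary on $\cX$ of its restriction to $F'$.}

For $v' \in \cS$ and $u \in \End(A_{v'})$, let $D(u) = (u \times 1)^*\cP \in \Pic(X_{v'})$. This identifies the trace zero elements of $\End_{\fO}(A_{v'}) \otimes \QQ$ with $\varepsilon \Pic(X_{v'}) \otimes \QQ$. For $v \in \Sigma$ we define the $L$-vector space
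\[ Z_v = \Big( \bigoplus_{v' \mid v} \varepsilon \Pic(X_{v'}) \otimes \QQ \Big)^{\Gal(F'/F)}. \]
Tate's theorem \cite{Tat} gives $Z_v \otimes \Qp = H^0(F_v, V)$ for $v \nmid p$.

\begin{definition}
 The pair $(f, F)$ is \emph{regular} if, for each $v \in \Sigma$, the restriction of $\rho_\lambda$ to $G_{F_v}$ is not scalar.
\end{definition}

Here $\lambda$ is any prime whose residue characteristic differs from that of $v$. The choice does not matter, by local--global compatibility \cite{Car86b}.

\begin{lemma}\label{lemma:regular}
 The pair $(f, F)$ is regular if $F = \QQ$, or if $f$ has CM and $F/\QQ$ is Galois.
\end{lemma}

\begin{proof}
 Suppose $\rho_\lambda$ is scalar on $G_{\QQ_\ell}$. Then some twist of $f$ has level prime to $\ell$, and its Hecke polynomial at $\ell$ has a double root. This is impossible in weight 2 \cite{CE}.

 Now let $\rho_\lambda = \Ind_K^{\QQ} \psi$, and let $v \mid \ell$. If $v$ does not split in $FK$, then $G_{F_v}$ contains an element outside $G_K$, and its image has trace zero. If $v$ splits in $FK$, then $\ell$ splits in $K$, because $[F_v : \QQ_\ell]$ is odd. The two eigenvalues of a Frobenius element are then algebraic numbers with different valuations at a place above $\ell$.
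\end{proof}

\subsection{Shimura curves}

In \S\S3.2--3.4 we assume $F \ne \QQ$. Take the quaternion algebra over $F$ which is split at all finite places and at exactly one real place. For an open subgroup $U = \prod U_v$ of $\GL_2(\widehat{\cO}_F)$, let $C_U/F$ be its Shimura curve. It is projective and connected, so its geometric components have a common genus.

Let $U(N)$ denote the principal congruence subgroup. We use the following facts, for $U \subseteq U(N)$ with $N \ge 3$.
\begin{enumerate}[(S1)]
 \item The genus of $C_U$ is at least 2, and every degeneracy map $C_{U'} \to C_U$ is \'etale \cite[\S4.1]{YZ}.
 \item If $U_v$ is maximal, $C_U$ has a smooth projective model at $v$. Degeneracy maps between such curves, defined by elements with trivial $v$-component, extend to finite \'etale maps \cite{Car86a}, \cite[\S4.2]{YZ}.
 \item If $U_w$ is maximal, the curve $Y$ of level $U \cap U_0(w)$ has a regular semistable model at $w$, to which both degeneracy maps $\pr_1, \pr_2 : Y \to C_U$ extend. Its special fibre is $W_1 + W_2$, where $\pr_i$ maps $W_i$ isomorphically onto the special fibre of $C_U$. Each geometric connected component consists of one component of $W_1$ and one of $W_2$. On $W_1$ we have $\pr_2 = \Frob_w \circ \pr_1$ \cite[\S10]{Car86a}, \cite[\S10]{Jar}.
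\end{enumerate}
To obtain the last formula one may have to interchange the $\pr_i$ and compose $\pr_2$ with an automorphism given by the centre; we assume this done. Statement (S3) is usually given for $U$ sufficiently small away from $w$, and it descends along the \'etale covers of (S2).

Fix coprime integers $N_1, N_2 \ge 3$ and a level $U \subseteq U(N_1N_2)$. Write $C = C_U$, and let $J$ be its Jacobian. For $w$ as in (S3), let $T_w = \pr_{2*}\pr_1^* \in \End J$.

\begin{lemma}\label{lemma:param}
 We can choose $U$ and homomorphisms $\alpha: J \to A_F$, $\alpha': A_F \to J$ such that $\alpha\alpha'$ is a positive integer and
 \[ \alpha T_w = a_w \alpha, \qquad T_w \alpha' = \alpha' a_w \]
 for some $a_w \in \fO$, whenever $U_w$ is maximal. We can arrange that $U_w$ is maximal at any one given place $w$ of good reduction for $A_F$.
\end{lemma}

\begin{proof}
 The $\rho_\lambda$ are absolutely irreducible over every totally real field. By solvable base change and descent \cite[\S1]{BLGHT}, their restrictions to $G_F$ come from a Hilbert newform of parallel weight 2. This form is unramified where $A_F$ has good reduction, and it transfers to our quaternion algebra.

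 By \cite{Car86b} and Faltings' theorem \cite{Fal}, $A_F$ is then isogenous to a power of a simple factor $A_0$ of $J$, for suitable $U$. Shrinking $U$ at $N_1N_2$ makes the multiplicity of $A_0$ in $J$ as large as we wish, which gives $\alpha$ and $\alpha'$. Each $T_w$ acts on the $A_0$-isotypic part of $J$ by an algebraic integer in the centre of $\End(A_F) \otimes \QQ$. This centre lies in $L$, by absolute irreducibility.
\end{proof}

Let $\gamma$ be the genus of the components of $C$. Define $\iota: C \to J$ by $\iota(x) = (2\gamma-2)x - K_x$, where $K_x$ is the canonical class of the component containing $x$. Since $\pr_1$ and $\pr_2$ are \'etale, $\iota$ commutes with $T_w$ and with its transpose. The maps
\[ \phi = \alpha \iota : C \to A, \qquad \phi' = \alpha'^\vee \iota : C \to A^\vee \]
therefore satisfy
\begin{equation}\label{eq:eigen}
 \sum_{\pr_1(y) = x} \phi(\pr_2 y) = a_w \phi(x), \qquad \sum_{\pr_2(y) = x} \phi'(\pr_1 y) = a_w^\vee \phi'(x).
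\end{equation}
The endomorphism $d = \phi_* \phi'^* = \pm (2\gamma-2)^2 \alpha\alpha'$ of $A$ is a non-zero integer.

For each $v$, let $U^{(v)}$ be obtained from $U$ by making $U_v$ maximal. It lies in $U(N_1)$ or in $U(N_2)$, so (S1) and (S2) apply to it. Choose a regular projective model $\cC$ of $C$ over $\cO_F$ which dominates the smooth model of $C_{U^{(v)}}$ at each $v$, and equals it when $U_v$ is maximal. Pulling back the canonical bundles of these smooth models gives a line bundle $\omega$ on $\cC$ extending $\Omega^1_C$.

\begin{lemma}\label{lemma:omega}
 Suppose $U_w$ is maximal. There is a regular projective model $\cY$ of $Y$ over $\cO_F$, equal at $w$ to the model of (S3), such that $\pr_1$ and $\pr_2$ extend to maps $\cY \to \cC$ and
 \[ \pr_1^* \omega \otimes \pr_2^* \omega^{-1} \cong \cO_{\cY}(W_1 - W_2). \]
\end{lemma}

\begin{proof}
 On $Y$ both pullbacks are $\Omega^1_Y$, by (S1). At $v \ne w$, choose $\cY$ to dominate $\cC$ through both maps, and also the smooth model of level $U^{(v)} \cap U_0(w)$. By (S2), both $\pr_i^*\omega$ are then the pullback of the canonical bundle of the latter. So the identification extends over $v$.

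 At $w$, the map $\pr_1$ is \'etale on the generic fibre and at the generic points of $W_1$. After unramified base change we can work on one geometric component. There the dualizing sheaf of $\cY$ is $\pr_1^*\omega(\delta W_2)$ for some integer $\delta$. Let $s = W_1 \cdot W_2 > 0$. Taking degrees on $W_1$ gives $2\gamma - 2 + s = 2\gamma - 2 + \delta s$, so $\delta = 1$. By symmetry the dualizing sheaf is also $\pr_2^*\omega(W_1)$.
\end{proof}

\subsection{Definitions: symbols}

Let $\mathcal{Z}$ be a regular flat projective curve over $\cS$. Morphisms from its generic fibre to $A^\vee$ or $A$ extend to $\mathcal{Z}$, because abelian varieties contain no rational curves. Given $P: \mathcal{Z} \to \cA^\vee$ and $Q: \mathcal{Z} \to \cA$, let $\cL_P$ on $\mathcal{Z} \times \cA$ and $\cL_Q$ on $\mathcal{Z} \times \cA^\vee$ be the pullbacks of $\cP$.

\begin{definition}
 For $\cM \in \Pic \mathcal{Z}$, let $\langle \cM; P, Q \rangle \in \CH^2(\cX)$ be the pushforward of $c_1(\cM)\, c_1(\cL_P)\, c_1(\cL_Q)$ from $\mathcal{Z} \times_{\cS} \cX$ to $\cX$.
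\end{definition}

This symbol is additive in each of its three arguments.

\begin{lemma}\label{lemma:symbol}\mbox{}
 \begin{enumerate}[(i)]
  \item Let $q: \mathcal{Z}' \to \mathcal{Z}$ be a generically finite map of such curves, and let $Q : \mathcal{Z}' \to \cA$. Then $\langle q^*\cM; P \circ q, Q \rangle = \langle \cM; P, \Tr_q Q \rangle$. The same holds with the roles of $P$ and $Q$ exchanged.
  \item Let $W$ be an irreducible component of the fibre of $\mathcal{Z}$ at $v'$, with normalization $\widetilde{W}$. Then $\langle \cO(W); P, Q \rangle = i_{v'*} D(u)$, where $i_{v'}: X_{v'} \to \cX$ is the inclusion and $u$ is the composite
  \[ A_{v'} \xrightarrow{P^*} \Pic^0(\widetilde{W}) \xrightarrow{Q_*} A_{v'}. \]
 \end{enumerate}
\end{lemma}

\begin{proof}
 (i) By the projection formula, it is enough to show that $q_* c_1(\cL_Q) = c_1(\cL_{\Tr_q Q})$ on $\mathcal{Z} \times \cA^\vee$. The two sides agree over the generic points of $\mathcal{Z}$, so their difference is pulled back from $\mathcal{Z}$. Both restrict trivially to the zero section, so the difference vanishes.

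 (ii) The pushforward of $c_1(\cL_P) c_1(\cL_Q)$ from $\widetilde{W} \times X_{v'}$ is a divisor class on $X_{v'}$ which is trivial on both axes. Its restriction to $\{a\} \times A^\vee_{v'}$ is the class defined by the point $Q_* P^*(a)$. By the seesaw principle it equals $D(u)$.
\end{proof}

\subsection{The classes}

For a place $w$ of good reduction, let $\pi_w$ be the Frobenius endomorphism of $A$ modulo $w$.

\begin{theorem}\label{thm:classes}
 Let $U$ be as in Lemma \ref{lemma:param}. There is an integer $n \ge 1$ with the following property. For every $w$ with $U_w$ maximal and every $b \in \fO$, there is a class $\xi_{w,b} \in \sK(X)$ whose boundary at $v' \in \cS$ is $n D(b\pi_w)$ if $v' \mid w$, and is zero otherwise.
\end{theorem}

\begin{proof}
 Choose $\sum_i b_i \otimes b_i' \in \fO \otimes \fO$, a multiple of the diagonal idempotent of $L \otimes L$, with $n_0 = \sum_i b_i b_i'$ a positive integer. Then
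 \begin{equation}\label{eq:idem}
  \sum_i b_i a \otimes b_i' = \sum_i b_i \otimes b_i' a \qquad (a \in \fO).
 \end{equation}
 Base change $\cC$ and $\cY$ to $\cS$ and resolve singularities, in such a way that $\pr_1$ and $\pr_2$ still extend. For a line bundle $\cM$ on $\cY$, pulled back to the resolution, put
 \[ \Theta(\cM) = \sum_i \left\langle \cM;\ b_i^\vee \phi' \pr_1,\ b b_i' \phi \pr_2 \right\rangle \in \CH^2(\cX). \]
 Lemma \ref{lemma:symbol}(i) and \eqref{eq:eigen} give
 \begin{align*}
  \Theta(\pr_1^*\omega) &= \sum_i \langle \omega;\ b_i^\vee \phi',\ b b_i' a_w \phi \rangle, \\
  \Theta(\pr_2^*\omega) &= \sum_i \langle \omega;\ (b_i a_w)^\vee \phi',\ b b_i' \phi \rangle.
 \end{align*}
 These are equal by \eqref{eq:idem}, so $\Theta(\cO(W_1 - W_2)) = 0$ by Lemma \ref{lemma:omega}. The divisor $W_1 + W_2$ is the whole fibre at $w$, so its class is killed by the class number $h$ of $F$. Hence $2h\, \Theta(\cO(W_1)) = 0$.

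 We evaluate this by Lemma \ref{lemma:symbol}(ii). Near $w$ the maps to $\cA$ and $\cA^\vee$ are defined before resolving, so exceptional curves contribute nothing. On $W_1$ we have $\pr_2 = \Frob_w \circ \pr_1$, so the endomorphism we obtain is
 \[ \sum_i b b_i'\, \phi_* (\Frob_w)_* \phi'^*\, b_i = n_0 d\, b\pi_w. \]
 With $e$ the ramification index of $w$ in $F'$, we conclude that
 \[ 2 h n_0 d e \sum_{v' \mid w} i_{v'*} D(b\pi_w) = 0 \quad \text{in } \CH^2(\cX). \]
 By \eqref{eq:loc}, some class in $\sK(X_{F'})$ has boundary $2hn_0|d|\,[F':F]\, D(b\pi_w)$ above $w$ and zero elsewhere on $\cS$. This boundary is Galois-invariant. So the norm of the class to $F$ has the required property, with $n = 2hn_0|d|\,[F':F]^2$.
\end{proof}

\subsection{Surjectivity of the boundary}

We allow $F = \QQ$ again.

\begin{theorem}\label{thm:boundary}
 If $(f,F)$ is regular, then $\partial: \varepsilon\sK(X) \otimes \QQ \to \bigoplus_{v \in \Sigma} Z_v$ is surjective.
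\end{theorem}

\begin{proof}
 Let $v \in \Sigma$ with $Z_v \ne 0$. The restriction of $\rho_\lambda$ to $G_{F_v}$ is semisimple and has a non-scalar endomorphism. So, after extending scalars, it is a sum of two characters. These are distinct by regularity, and hence $\dim_L Z_v = 1$.

 The lifts of Frobenius generate the Weil group, so one of them, say $\sigma$, has non-scalar image. Let $E$ be the field fixed by $\sigma$ and by the kernel of $\rho$ on inertia. Then $E/F_v$ is finite, abelian and totally ramified, and $A$ has good reduction over $E$. The Frobenius endomorphism $\pi$ of this reduction acts as $\rho(\sigma)$. It commutes with $\rho(G_{F_v})$ and does not lie in $L$. So its trace zero part $\pi^0$ spans $Z_v$ over $L$.

 We claim that there is an allowable field $F_1 \supsetneq F$ with a place $w \mid v$ such that $F_{1,w} = E$. Write $E/F_v$ as a tower of cyclic extensions $k'/k$ of prime degree, and realize the steps one at a time. A step of odd degree is the completion of a global cyclic extension of the same degree, by Grunwald--Wang. For a quadratic step, weak approximation gives a totally real cubic extension with local algebra $k' \times k$. Finally, add a totally real cubic extension in which the chosen place splits. This proves the claim.

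 Enlarge $F'$ to contain $F_1$, and apply Lemma \ref{lemma:param} and Theorem \ref{thm:classes} to $F_1$ and $w$. Consider the norm of $\varepsilon\xi_{w,b}$ to $F$. Its boundary vanishes away from $v$. At $v$ it is a non-zero rational multiple of $b\pi^0$, since $\pi^0$ is fixed by $G_{F_v}$. As $b$ varies, these boundaries span $Z_v$.
\end{proof}

\section{Classes in \'etale cohomology}\label{sect:local}

\subsection{Definitions}

Let $m$ be a power of $p$, and let $x \in \varepsilon H^3_{\mot}(X, \ZZ/m(2))$. The \'etale class of $x$ vanishes on $\overline{X}$. So the Hochschild--Serre spectral sequence gives an element $\bar{x} \in H^1(F, H^2(\overline{X}, \ZZ/m(2)))$. Applying $\varepsilon$ to the coefficients, we obtain
\[ \cl(x) \in H^1(F, R^0(1)/m), \]
which maps back to $n_\varepsilon \bar{x}$. In the limit we obtain maps
\[ \cl: \varepsilon\sK(X) \to H^1(F, R^0(1)), \qquad \cl: \varepsilon\sN(X) \to \bigoplus_p H^1(F, R^0(1) \otimes \Qp/\Zp). \]

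\begin{lemma}\label{lemma:inj}
 The kernel of $\cl$ on $\varepsilon\sN(X)$ is killed by $n_\varepsilon^3$.
\end{lemma}

\begin{proof}
 If $\cl(x) = 0$, then the \'etale class of $n_\varepsilon x$ lies in the second step of the Hochschild--Serre filtration. The two remaining graded pieces are each killed by $\varepsilon$. So the \'etale class of $n_\varepsilon^3 x$ is zero, and we apply Merkurjev--Suslin.
\end{proof}

\subsection{Local properties}

We pair $R^0$ with itself by $(u,u') \mapsto \Tr_{L/\QQ} \Tr(uu')$. This pairing is non-degenerate, and it is perfect for almost all $p$. As usual, $H^1_f$ of a lattice or of a divisible quotient is the preimage or image of the subspace defined in \cite{BK}.

\begin{proposition}\label{prop:local}
 There is an integer $n \ge 1$, independent of $p$, $m$ and $v$, with the following property. Let $v$ be a finite place of $F$ and let $x \in \varepsilon H^3_{\mot}(X, \ZZ/m(2))$. If $v \in \Sigma$, assume that $x$ has zero boundary above $v$. Then $n \loc_v \cl(x)$ is orthogonal to $H^1_f(F_v, R^0)$ under the local Tate pairing.
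\end{proposition}

\begin{proof}
 At the cost of a factor dividing $[F':F]$, we can replace $F_v$ by $k = F'_{v'}$.

 \emph{Case 1: $v \in \Sigma$ and $v \nmid p$.} The class $x$ extends to $\cX_{\cO_k}$. By smooth proper base change, $\cl(x)$ is unramified. So is every element of $H^1_f(k, R^0)$, and unramified classes are orthogonal.

 For the other cases we express the pairing on $X_k$. Regard $\End_{\Zp} T_pA$ as a summand of $H^2(\overline{X}, \Zp(1))$, so that $1$ corresponds to $c_1(\cP)$. The top self-intersection of $u$ is $\pm(2g)! \det u$. Polarizing, we find that
 \[ u \cdot u' \cdot c_1(\cP)^{2g-2} = \pm (2g-2)!\, \Tr_{L/\QQ}\Tr(uu') \qquad (u, u' \in R^0). \]
 Say that $\beta \in H^3_{\et}(X_k, \mu_m)$ \emph{represents} $c \in H^1(k, R^0)$ if it vanishes on $\overline{X}$ and its Hochschild--Serre image is $\pm c$. For such $\beta$, multiplicativity of the spectral sequence gives
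 \begin{equation}\label{eq:pairing}
  n_\varepsilon \int_{X_k} x \cup \beta \cup c_1(\cP)^{2g-2} = \pm (2g-2)!\, \langle \cl(x), c \rangle.
 \end{equation}
 Here $\int_{X_k}$ is the trace map from $H^{4g+2}_{\et}(X_k, \ZZ/m(2g+1))$ to $H^2(k, \mu_m) = \ZZ/m$. So it suffices to show that the integral vanishes for $c$ in a subgroup of $H^1_f(k, R^0)$ whose index is finite, and is equal to 1 for all but finitely many of the remaining pairs $(p, v)$.

 \emph{Case 2: $v \in \Sigma$ and $v \mid p$.} Let $\cG = \cA[p^\infty]$ over $\cO_k$. By Proposition \ref{prop:pdiv}, we may suppose that $c$ comes from an extension $\widetilde{\cG}$ of $\cG$ by $\cG$. Let $\delta$ be the connecting map in flat cohomology for
 \[ 0 \to \cA[m] \to \widetilde{\cG}[m] \to \cA[m] \to 0. \]
 Multiplication by $m$ on the two factors of $\cX_{\cO_k}$ defines torsors $\tau$ and $\tau'$ under $\cA[m]$ and $\cA^\vee[m]$. Put
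 \[ \beta = \delta(\tau) \cup \tau' \in H^3_{\mathrm{fl}}(\cX_{\cO_k}, \mu_m). \]
 On the generic fibre $\delta(\tau) = \pm c \cup \tau$. On $\overline{X}$ the classes $\tau$ and $\tau'$ are the identity tensors. Hence $\beta$ represents $c$.

 We now use the $p$-adic \'etale Tate twists $\fT(r)$ modulo $m$ of Sato \cite[\S\S1.1, 1.4]{Sat}. These are complexes on smooth $\cO_k$-schemes, defined for every $p$, which restrict to $\mu_m^{\otimes r}$ on the generic fibre. They have products and proper pushforwards extending the usual ones. We have $\fT(1) = \mathbf{G}_m \otimes^{\mathbf{L}} \ZZ/m[-1]$, so $\fT(1)$ computes the flat cohomology of $\mu_m$. Also $\fT(2)$ is the \'etale motivic complex $\ZZ/m(2)$, by \cite{Gei}.

 By \eqref{eq:loc}, the class $x$ comes from $H^3(\cX_{\cO_k}, \fT(2))$. The classes $\beta$ and $c_1(\cP)$ come from $\fT(1)$. So the integral in \eqref{eq:pairing} comes from $H^2(\cO_k, \fT(1))$. This group is zero, since $\cO_k$ has trivial Picard and Brauer groups.

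 \emph{Case 3: $v \notin \Sigma$.} There are finitely many such $v$. Let $T^+ \subset T_pA$ be the toric part, and put
 \[ R^+ = \Hom_{\fO \otimes \Zp}(T_pA/T^+, T^+) \subset R^0, \qquad V^+ = R^+[1/p]. \]
 Then $R^+ \cong \Zp(1)^g$. The monodromy pairing of $A$ is non-degenerate, so $V^+$ is the kernel of the monodromy operator on $V$.

 Suppose $v \nmid p$. Then $H^0(k, V) = H^0(k, V(1)) = 0$, and the same holds for $R^0/p$ for almost all $p$. By local duality and the Euler characteristic formula, $H^1(k, R^0)$ is finite, and is zero for almost all $p$. So there is nothing to prove.

 Suppose $v \mid p$. We claim that $H^1(k, V^+)$ maps onto $H^1_f(k, V)$. Its image lies in $H^1_g(k,V)$, because all of $H^1(k, \Qp(1))$ lies in $H^1_g$. Frobenius acts on $\mathbf{D}_{\mathrm{cris}}(V(1)) = \mathbf{D}_{\mathrm{cris}}(V^+(1))$ with slope $-2$, so $H^1_g(k,V) = H^1_f(k,V)$. This space has dimension $g[k:\Qp]$. On the other hand, $H^1(k, V^+)$ has dimension $g[k:\Qp] + g$, and the kernel of the map is a quotient of $H^0(k, V/V^+)$, which has dimension $g$. The claim follows.

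 So we may suppose that $c$ comes from $H^1(k, R^+)$. It is then represented by a sum of classes $\beta = z \cup a \cup a'$. Here $z$ is the Kummer class of an element of $k^\times$. The classes $a \in H^1(A_k, \ZZ/m)$ and $a' \in H^1(A^\vee_k, \ZZ/m)$ come from the uniformizations by split tori, which are topological coverings of Berkovich spaces \cite{Ber90}.

 The class $x \cup c_1(\cP)^{2g-2}$ lies in $\CH^{2g}(X_k, 1; \ZZ/m)$, so it is supported on a closed subscheme $Z$ of dimension at most 1. The Berkovich space of $Z$ has topological dimension at most 1, so $a \cup a'$ restricts to zero on it. By the comparison theorem \cite{Ber93}, $a \cup a'$ also vanishes in $H^2_{\et}(Z, \ZZ/m)$. Hence the product in \eqref{eq:pairing} is zero.
\end{proof}

Let $\Sel(F, -)$ denote the Bloch--Kato Selmer group. The local $H^1_f$ subgroups for Cartier dual modules are exact annihilators of one another \cite[Proposition 3.8]{BK}. Letting $m$ grow in Proposition \ref{prop:local}, we deduce:

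\begin{corollary}\label{cor:local}\mbox{}
 \begin{enumerate}[(i)]
  \item There is an integer $n \ge 1$ such that $n \cl(x) \in \bigoplus_p \Sel(F, R^0(1) \otimes \Qp/\Zp)$ for every $x \in \varepsilon\sN(X)$ with zero boundary on $\cS$.
  \item Let $\xi \in \varepsilon\sK(X)$. If $v \notin \Sigma$, or if $\xi$ has zero boundary above $v$, then $\loc_v \cl(\xi) \in H^1_f(F_v, R^0(1))$. \qed
 \end{enumerate}
\end{corollary}

\section{Bounding Selmer groups}\label{sect:selmer}

\subsection{The adjoint Selmer group}\label{sect:adjsel}

We need a quantitative form of Carayol's lemma \cite{Car94} that a deformation is determined by its trace.

\begin{lemma}\label{lemma:trace}
 Let $R'$ be the $(\fO \otimes \Zp)$-span of $\rho(G_F)$, and suppose $sR \subseteq R'$ for an integer $s \ge 1$. Let $c: G_F \to R^0 \otimes \Qp/\Zp$ be a cocycle with $\Tr(c(\sigma)\rho(\sigma)) = 0$ for all $\sigma$. Then $2s^3c$ is a coboundary.
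\end{lemma}

\begin{proof}
 Extend $\Delta(\sigma) = c(\sigma)\rho(\sigma)$ linearly to the group ring over $\fO \otimes \Zp$. Then $\Delta(xy) = \Delta(x)\rho(y) + \rho(x)\Delta(y)$, and $\Tr \Delta = 0$. If $\rho(x) = 0$, it follows that $\Tr(\Delta(x) R') = 0$. The trace form on $R$ is perfect, so $s\Delta(x) = 0$. Thus $s\Delta$ descends to a derivation $\Delta': R' \to R \otimes \Qp/\Zp$.

 Let $e_{ij}$ be the matrix units, and put $x_i = se_{i1}$ and $y_i = se_{1i}$. Then $\sum x_iy_i = s^2$, and $\sum xx_i \otimes y_i = \sum x_i \otimes y_ix$ for $x \in R'$. This identity holds in the tensor square of $R'$ over $\fO \otimes \Zp$, since that embeds in the tensor square of $R$. Applying $a \otimes b \mapsto \Delta'(a)b$ gives
 \[ s^2\Delta'(x) = \mu x - x\mu, \qquad \text{where } \mu = \sum \Delta'(x_i)y_i. \]
 So $s^3c(\sigma) = \mu - \rho(\sigma)\mu\rho(\sigma)^{-1}$. Replacing $\mu$ by $2\mu - \Tr\mu$ proves the lemma.
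\end{proof}

\begin{theorem}\label{thm:selmer}
 For any $f$ and any allowable $F$, the groups
 \[ \bigoplus_p \Sel(F, R^0 \otimes \Qp/\Zp) \quad\text{and}\quad \bigoplus_p \Sel(F, R^0(1) \otimes \Qp/\Zp) \]
 are finite.
\end{theorem}

\begin{proof}
 Each $p$-part is cofinitely generated, so for the first group it is enough to bound the exponent. By restriction and corestriction we may assume $F \ne \QQ$. Fix $U$ as in Lemma \ref{lemma:param}.

 Let $c$ be a cocycle representing a class in $\Sel(F, R^0 \otimes \Qp/\Zp)$. Let $w \nmid p$ be unramified in $F'$, with $U_w$ maximal, and put $\kappa = \cl(\varepsilon\xi_{w,b})$. The local pairings $\langle \kappa, c \rangle_v$ sum to zero. The terms at finite $v \ne w$ vanish by Corollary \ref{cor:local}(ii), and those at real places are killed by 2.

 The motivic boundary at $w$ is compatible with the residue map in Galois cohomology. So the residue of $\kappa$ at $w$ is, up to sign, a fixed non-zero multiple of the trace zero part of $b\pi_w$. Since $\pi_w$ acts on $T_pA$ as $\rho(\Frob_w)$, we obtain
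 \[ n_1 \Tr_{L/\QQ}\left( b \Tr(c(\Frob_w)\rho(\Frob_w)) \right) = 0 \qquad \text{for all } b \in \fO, \]
 where $n_1 \ge 1$ is independent of $p$, $c$ and $w$. Let $n_2 = n_1 |\operatorname{disc} L|$. By Chebotarev's theorem, $n_2c$ satisfies the hypothesis of Lemma \ref{lemma:trace}.

 The integer $s$ of that lemma exists by absolute irreducibility, and we may take it to be a power of $p$. We may take $s = 1$ for almost all $p$, because $A[\lambda]$ is absolutely irreducible over $F$ for almost all $\lambda$ \cite{Fal, Zar}. So the first group has finite exponent.

 In particular $H^1_f(F, V) = 0$. We have $H^0(F,V) = H^0(F,V(1)) = 0$, so the Poitou--Tate formula \cite{FPR} reads
 \begin{multline*}
  \dim H^1_f(F, V) - \dim H^1_f(F, V(1)) \\ = \sum_{v \mid p} \dim_{\Qp} \frac{\mathbf{D}_{\mathrm{dR}}(F_v, V)}{\operatorname{Fil}^0} - \sum_{v \mid \infty} \dim H^0(F_v, V).
 \end{multline*}
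 Both sums equal $g[F:\QQ]$, since each $\rho_\lambda$ is odd with Hodge--Tate weights 0 and 1. So $H^1_f(F, V(1)) = 0$, and each $p$-part of the second group is finite. For almost all $p$ it is dual to the $p$-part of the first group \cite{Fla90}, and hence is zero.
\end{proof}

\subsection{Consequences for the adjoint motive}

\begin{theorem}\label{thm:good}
 If $(f,F)$ is regular, then $\Ad(f)_F$ is good.
\end{theorem}

\begin{proof}
 Condition (b) of Definition \ref{def:good} is contained in Theorem \ref{thm:boundary}.

 For (a), let $x \in \varepsilon\sN(X)$. Its boundary is Galois-invariant and satisfies $\varepsilon\partial x = n_\varepsilon\partial x$. Applying $\varepsilon$ and the norm, we see that $n_\varepsilon[F':F]\,\partial x$ lies in the image of $\bigoplus_{v \in \Sigma} Z_v$. By Theorem \ref{thm:boundary}, the class $n_\varepsilon[F':F]\,x$ is congruent modulo $\varepsilon\sK(X) \otimes \QQ/\ZZ$ to a class with zero boundary on $\cS$. Such classes form a group of finite exponent, by Lemma \ref{lemma:inj}, Corollary \ref{cor:local}(i) and Theorem \ref{thm:selmer}. Now (a) follows from \eqref{eq:bloch}.

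 For (c), the image of the regulator lies in $H^1_g$ by \cite{NN}. Let $S$ be a finite set of finite places containing those of bad reduction and those above $p$. Put $Z_v = 0$ for $v \notin \Sigma$. Choose $\xi_1, \dots, \xi_r \in \varepsilon\sK(X)$ whose boundaries vanish outside $S$ and form a basis of $\bigoplus_{v \in S} Z_v$.

 Their regulators are linearly independent over $\Qp$. For suppose that $\xi = \sum a_i\xi_i$, with $a_i \in \Zp$, has regulator zero. Then $\xi \otimes \Qp/\Zp$ gives a divisible subgroup of $\varepsilon\sN(X)$ killed by $\cl$. This subgroup is zero by Lemma \ref{lemma:inj}. Taking boundaries shows that all the $a_i$ vanish.

 On the other hand $H^1_f(F, V(1)) = 0$. So the classes in $H^1_g(F, V(1))$ unramified outside $S$ embed in
 \[ \bigoplus_{v \in S} H^1_g(F_v, V(1)) / H^1_f(F_v, V(1)). \]
 By \cite[\S3]{BK}, the term at $v$ has the same dimension as the invariants of the Weil--Deligne representation of $V$ at $v$. This dimension is independent of $p$ \cite{Car86b, Sai}, so it equals $\dim_{\QQ} Z_v$. The sum therefore has dimension $r$, and the $\xi_i$ span these classes. Letting $S$ grow gives (c).
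\end{proof}

\section{K3 and abelian surfaces}

\subsection{Comparison with adjoint motives}

Now let $X$ be a K3 or abelian surface over $\QQ$ with $t \le 3$. The motive $h^2(X)$ is the sum of a transcendental motive $t_2(X)$ and an Artin motive tensored with $\LL$ \cite{KMP}.

Over $\Qb$ we have $t_2(X) \cong t_2(B)$ for an abelian surface $B$ of Picard number $6 - t$. For K3 surfaces this follows from Morrison's Shioda--Inose structures \cite{Mor} and from \cite{Ped}. (These results are stated over $\mathbf{C}$, and they descend to $\Qb$ by specialization.)

The surface $B$ is isogenous to the square of an elliptic curve, or has quaternionic multiplication. So, over a large enough number field $F_0$,
\[ V_pB \otimes \Qb_p = \rho_0^{\oplus 2}, \]
with $\rho_0$ semisimple of dimension 2 and cyclotomic determinant. The restriction of $T(X) \otimes \Qb_p$ to $G_{F_0}$ is the non-trivial part of $\ad^0\rho_0$.

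\begin{lemma}\label{lemma:lift}
 Let $r: G_{\QQ} \to \SO_3(\Qb_p)$ be a continuous representation with no non-zero invariant vector, isomorphic to $\ad^0\rho_0$ on an open subgroup. Then $r \cong \ad^0\rho_\lambda$ for a weight 2 newform $f$ whose abelian variety is, over $\Qb$, an isogeny factor of a power of $B$.
\end{lemma}

\begin{proof}
 Identify $\SO_3$ with $\operatorname{PGL}_2$. By Tate's lifting theorem \cite{Pat}, $r$ lifts to a representation $\rho_1: G_{\QQ} \to \GL_2(\Qb_p)$. Isomorphic semisimple orthogonal representations are conjugate in $\operatorname{O}_3 = \SO_3 \times \{\pm 1\}$. So $\rho_1 \cong \rho_0 \otimes \nu$ on an open subgroup, for some character $\nu$.

 Every $p$-adic character of $G_{\QQ}$ is a square times a character of finite order. So we can twist $\rho_1$ to make its determinant cyclotomic up to finite order. Then $\nu$ has finite order, and after enlarging $F_0$ we have $\rho_1|_{G_{F_0}} \cong \rho_0$.

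 The representation $\rho_1$ is semisimple, and it is irreducible because $r$ has no invariants. By Frobenius reciprocity it occurs in the Tate module of a simple factor $A$ of $\operatorname{Res}_{F_0/\QQ} B$. Let the division algebra $\End(A) \otimes \QQ$ have centre $L$ and index $s$. By Faltings' theorem, $V_pA \otimes \Qb_p$ has $[L:\QQ]$ irreducible constituents, each of multiplicity $s$. They have the same dimension, since $V_pA$ is free over $L \otimes \Qp$. Hence $\dim A = s[L:\QQ]$.

 The division algebra has dimension $s^2[L:\QQ]$ and acts on the $\QQ$-vector space $\operatorname{Lie} A$, so $s = 1$. Thus $A$ is of $\GL_2$-type, and it is modular by \cite{Rib, KW}.
\end{proof}

\begin{proposition}\label{prop:summand}
 Suppose either that $t = 2$ and $H_0$ is a ring class field of $K$, or that $t = 3$, $\det T(X) = 1$ and $H_0 = \QQ$. Then the motive $M = t_2(X) \otimes h(\Spec H_0)$ over $\QQ$ is a direct summand of a sum of motives $\Ad(f_i)_{\QQ}$. If $t = 2$, the $f_i$ have CM.
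\end{proposition}

\begin{proof}
 If $t = 3$, apply Lemma \ref{lemma:lift} to $r = T(X) \otimes \Qb_p$.

 If $t = 2$, then $T(X) \otimes \Qb_p = \Ind_K^{\QQ}\varphi$ for a character $\varphi$ of infinite order \cite{Liv}. Since $T(X)$ is orthogonal, $\varphi$ is trivial on the image of the transfer from $G_{\QQ}$. The same holds for each character $\chi$ of $\Gal(H_0/K)$. Writing $\epsilon_K$ for the quadratic character of $K$, we see that
 \[ r_\chi = \Ind_K^{\QQ}(\varphi\chi) \oplus \epsilon_K \]
 takes values in $\SO_3$ and satisfies the hypotheses of Lemma \ref{lemma:lift}. The resulting newform has CM by $K$, because $\epsilon_K$ occurs in its adjoint. The realization of $M$ is a sum of copies of the $\Ind_K^{\QQ}(\varphi\chi)$.

 In both cases we obtain a sum $M'$ of adjoint motives such that the realization of $M$ is a direct summand of that of $M'$. It remains to lift this to motives.

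 Over $\Qb$, both $M$ and $M'$ are summands of motives of powers of $B$. By Faltings' theorem, the identity component of the Zariski closure of the image of $\rho_0$ is $\GL_2$ or a maximal torus. By invariant theory, all Tate classes on powers of $B$ are therefore polynomials in divisor classes. Taking Galois invariants, we find that morphisms of motives span the Galois-equivariant maps between the realizations of $M$ and $M'$, in both directions.

 By Zariski density, there are $i: M \to M'$ and $j: M' \to M$ such that $ji$ is invertible on cohomology. The characteristic polynomial of $ji$ has rational coefficients and non-zero constant term. Evaluating it at $ji$ gives a homologically trivial endomorphism of $M$, which is nilpotent by Kimura's theorem \cite{Kimura}. Hence $ji$ is an automorphism of $M$.
\end{proof}

\subsection{The finiteness theorem}

\begin{theorem}\label{thm:main}
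 Let $X$ be a K3 or abelian surface over $\QQ$, and $H$ a number field. Suppose either that $t = 2$ and $H \subseteq H_0F$, with $H_0$ a ring class field of $K$ and $F/\QQ$ abelian of odd degree; or that $t = 3$, $\det T(X) = 1$ and $H = \QQ$.

 Then $\CH_0(X_H)_{\tors}$ is finite. For every $p$, the image of $\CH^2(X_H,1) \otimes \Qp$ under the regulator is $H^1_g(H, H^2_{\et}(X_{\Qb}, \Qp(2)))$.
\end{theorem}

\begin{proof}
 In the second case put $H_0 = F = \QQ$. The field $F$ is allowable. For the newforms $f_i$ of Proposition \ref{prop:summand}, the pairs $(f_i, F)$ are regular by Lemma \ref{lemma:regular}. So the motives $\Ad(f_i)_F$ are good, by Theorem \ref{thm:good}.

 Base changing Proposition \ref{prop:summand} to $F$, we see that $t_2(X) \otimes h(\Spec(H_0 \otimes F))$ is good. As a motive over $\QQ$ it has $t_2(X_H)$ as a direct summand. The complement of $t_2(X_H)$ in $h^2(X_H)$ is a summand of a sum of Lefschetz motives over number fields, so it is good too.

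 Thus $h^2(X_H)$ is good. The first assertion follows from Proposition \ref{prop:criterion}, and the second is condition (c) of Definition \ref{def:good}.
\end{proof}

\begin{remark}
 Every abelian extension of $K$ of odd degree lies in a field $H_0F$ as above. To see this, pass to the Galois closure over $\QQ$, and split its Galois group over $K$ into eigenspaces for complex conjugation. The plus part comes from an abelian extension of $\QQ$ of odd degree. The minus part is generalized dihedral over $\QQ$, so it lies in a ring class field.
\end{remark}

\appendix

\section{Extensions of $p$-divisible groups}

\subsection{Crystalline classes}

Here we prove the statement used in Case 2 of Proposition \ref{prop:local}. Let $k/\Qp$ be a finite extension with ramification index $e$. Let $\cG$ be a $p$-divisible group over $\cO_k$, with Tate module $T$.

\begin{proposition}\label{prop:pdiv}
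 The classes of extensions of $\cG$ by $\cG$ form a subgroup of finite index in $H^1_f(k, \End T)$. The index is 1 if $e < p-1$.
\end{proposition}

\begin{proof}
 A class $c \in H^1_f(k, \End T)$ defines an extension $0 \to T \to \widetilde{T} \to T \to 0$, in which $\widetilde{T}$ is a crystalline lattice with Hodge--Tate weights in $\{0,1\}$. By Kisin's theorem \cite{Kis}, $\widetilde{T}$ is the Tate module of a $p$-divisible group $\widetilde{\cG}$. By Tate's full faithfulness theorem we obtain a complex $\cG \to \widetilde{\cG} \to \cG$. If $e < p-1$ it is a short exact sequence, by Raynaud's theorem \cite{Ray}.

 In general, we use the exact equivalence between $p$-divisible groups and Breuil--Kisin modules of height at most 1; see \cite{Kis}, and \cite{Kim} for $p = 2$. These are free modules over a two-dimensional regular local ring $\mathfrak{S}$. Our complex corresponds to a complex $0 \to \fM \to \widetilde{\fM} \to \fM \to 0$ which is exact away from the closed point of $\Spec\mathfrak{S}$ \cite[\S3.3]{KiP}. Since the modules are free, it is left exact, and the cokernel on the right is killed by some $p^s$.

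 Pulling back along $p^s : \fM \to \fM$ gives an exact sequence $0 \to \fM \to \fM' \to \fM \to 0$ with $\fM'[1/p] = \widetilde{\fM}[1/p]$. The cokernel of the linearized Frobenius on $\fM'$ is an extension of two free $\cO_k$-modules, so it has no $p$-torsion. It is killed by the Eisenstein polynomial after inverting $p$, and hence also before. So $\fM'$ has height at most 1, and it defines an extension of $\cG$ by $\cG$ with class $p^sc$.

 Since $H^1_f(k, \End T)$ is finitely generated over $\Zp$, the index is finite.
\end{proof}

\end{document}
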